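\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[linesnumbered,boxed,ruled,vlined]{algorithm2e}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Pin}{\mathsf{Pin}}
\newcommand{\Try}{\mathsf{Try}}
\newcommand{\Add}{\mathsf{Add}}
\newcommand{\Seal}{\mathsf{Seal}}

\title{Randomly colouring simple hypergraphs\\ near the local lemma threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a $k$-uniform simple hypergraph with $n$ vertices and maximum degree $\Delta$. We show that an exactly uniform proper $q$-colouring of $H$ can be generated in expected time $O(k^3\Delta n\log q)$ whenever $q^{k-1}\ge Ck^3\Delta$, where $C$ is an absolute constant and $k,q\ge2$ are arbitrary. For a bounded number of colours, the best earlier algorithms (Feng, Guo, and Wang, 2022; Liu, Wang, Yin, Zhang, and Zhou, 2026) need about $\Delta^{2/k}$ of them. We also show that for $k,q\ge3$ sampling is intractable once $\Delta\ge C'q^{k-1}$. The computational transition therefore lies at $q=\Theta(\Delta^{1/(k-1)})$, which confirms a conjecture of Feng, Guo, and Wang.
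\end{abstract}

\section{Introduction}

Consider a constraint satisfaction problem in which a uniformly random assignment violates each constraint with probability at most $p$, and each constraint shares variables with at most $D$ others. If $\mathrm{e}p(D+1)\le1$, then a solution exists by the Lov\'asz local lemma \cite{EL75}, and the algorithm of Moser and Tardos \cite{MT10} finds one. Sampling a uniform solution is harder, and becomes intractable when $pD^2$ exceeds a constant \cite{BGGGS19,GGW21}. A long line of algorithms, including \cite{Moi19,GJL19,GLLZ19,FGYZ21,HWY22,WY24}, approached this barrier. Liu, Wang, Yin, Zhang, and Zhou \cite{LWYZZ26} recently reached it, with an exact sampler under the condition $4\mathrm{e}p(D+1)^2\le1$. Approximate samplers under asymmetric versions of this condition were given by Achlioptas \cite{Ach26} and by Jain, Mizgerd, and Pham \cite{JMP26}.

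The standard example is hypergraph colouring. A $q$-colouring of a $k$-uniform hypergraph with maximum degree $\Delta$ is \emph{proper} if it has no monochromatic hyperedge. Here $p=q^{1-k}$ and $D+1\le k\Delta$. So a proper colouring can be found when $q^{k-1}\ge\mathrm{e}k\Delta$, and sampled when $q^{k-1}\ge4\mathrm{e}k^2\Delta^2$. In general the square is necessary: Galanis, Guo, and Wang \cite{GGW21} proved hardness for $\Delta\ge5q^{k/2}$ and even $q,k\ge4$.

In their hard instances two hyperedges may share $k/2$ vertices. The gap has been expected to close for \emph{simple} (or linear) hypergraphs, where two hyperedges share at most one vertex. Frieze and Anastos \cite{FA17} sample colourings of simple hypergraphs when $q\ge\max\{C_k\log n,500k^3\Delta^{1/(k-1)}\}$, so their number of colours grows with the number $n$ of vertices. Feng, Guo, and Wang \cite{FGW22} avoid this dependence. Their approximate sampler takes time $\tilde O(\poly(\Delta k)n^{1.01})$ when $k\ge20(1+\delta)/\delta$ and $q\ge100\Delta^{(2+\delta)/(k-4/\delta-4)}$. They conjectured that the true exponent of $\Delta$ is about $1/k$, and in \cite{GGW21} the threshold is conjectured to be $\Delta=q^{k-1}$ up to factors polynomial in $k$. To our knowledge, the best bound for $q$ independent of $n$ has remained the general one of \cite{LWYZZ26}, whose exponent is $2/(k-1)$.

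We prove the conjecture of Feng, Guo, and Wang. Let $\mu$ be the uniform distribution on proper $q$-colourings.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ and an algorithm with the following property. Given a $k$-uniform simple hypergraph with $n$ vertices and maximum degree $\Delta$, where $k\ge2$, and an integer $q\ge2$ with
\[
q^{k-1}\ge Ck^3\Delta,
\]
it returns a colouring distributed exactly as $\mu$, in expected time $O(k^3\Delta n\log q)$.
\end{theorem}

The dependence on $q$ is optimal.

\begin{theorem}\label{thm:hard}
There is an absolute constant $C'$ such that the following holds for all $k,q\ge3$ and $\Delta\ge C'q^{k-1}$, unless $\mathbf{NP}=\mathbf{RP}$. On $k$-uniform simple hypergraphs of maximum degree at most $\Delta$, there is no FPRAS for the number of proper $q$-colourings, and no algorithm samples from $\mu$ within total variation distance $\epsilon$ in time $\poly(n,1/\epsilon)$.
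\end{theorem}

The two theorems place the transition between $q=(\Delta/C')^{1/(k-1)}$ and $q=(Ck^3\Delta)^{1/(k-1)}$. The ratio of these bounds is at most an absolute constant, and it tends to $1$ as $k\to\infty$. Theorem~\ref{thm:hard} improves the bound $\Delta\ge C_1kq^{k-1}\ln q$ of \cite{GGW21}. Its content is the case of odd $q$, since for even $q$, including $q=2$, hardness follows from known results on spin systems (see Section~\ref{sec:hard}). Frieze and Mubayi \cite{FM13} colour simple hypergraphs with $O_k((\Delta/\log\Delta)^{1/(k-1)})$ colours, so for fixed $k$ and large $q$ there is a range where colourings exist but cannot be sampled efficiently.

The sampler also gives an FPRAS with running time quadratic in $n$ (Corollary~\ref{cor:count}). It works for a wider class of constraints too (Theorem~\ref{thm:general}). In particular, it samples satisfying assignments of any $k$-CNF formula in which two clauses share at most one variable and each variable occurs at most $c2^k/k^3$ times. This is tight up to a factor $O(k^3)$ \cite{QW22}. Bounds of the form $2^k/\poly(k)$ were known for monotone formulas of this kind, where Hermon, Sly, and Zhang \cite{HSZ19} obtain $c2^k/k^2$, and for random formulas \cite{CLWYY25,HLY26}.

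Our algorithm colours one vertex at a time. It switches off the hyperedges at the vertex, proposes a colour, and then restores these hyperedges one by one, rejecting the proposal if one of them turns out to be violated. As long as the local lemma applies to the partially coloured instance, a hyperedge with $j$ uncoloured vertices is violated with probability $O(q^{-j})$. It can therefore almost always be restored without further work. In the remaining cases a Bernoulli factory reduces the decision to recursive calls. Lazy recursion of this kind goes back to Anand and Jerrum \cite{AJ22}, and He, Wang, and Yin \cite{HWY22} combined it with Bernoulli factories in the local lemma setting. Constraints are inserted one at a time in \cite{WY24,LWYZZ26,JMP26}. To reach degree $q^{k-1}/\poly(k)$ we need three further ingredients.

First, colouring vertices can destroy the local lemma condition. We give each vertex a \emph{budget}, which is charged whenever a hyperedge at that vertex is restored. A random rule colours the vertex before its budget runs out. The rule is chosen so that the reciprocal of the budget is a supermartingale, and this lets us analyse it without knowing why the budget is low.

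Second, a branch of the recursion may keep returning to a small dense region. We stop a branch after a short \emph{trail} of hyperedges, and \emph{seal} the trail by colouring its whole neighbourhood by rejection sampling. Sealing costs a factor of about $\Delta$, but only once per trail. Paying this factor once per hyperedge is what leads to the condition $pD^2\lesssim1$. The idea of amortising it over a block of nearly disjoint hyperedges comes from the $2$-block-trees of \cite{FGW22}, which extend the $2$-trees of Alon \cite{Alo91}.

Third, we have no useful bound on the number of rejection rounds from a particular state. We instead compare the expected number of visits to a state with the number of colourings that the state contains. In this comparison the number of rounds cancels exactly.

Our condition is stronger than that of the local lemma by a factor $O(k^2)$, and we do not know whether $q^{k-1}\ge Ck\Delta$ suffices. The constant $C$ that we obtain is large, and we do not give a deterministic counting algorithm.

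\section{Preliminaries}

Arithmetic operations and tosses of coins with a specified bias have unit cost.

\subsection{Hypergraphs and forbidden patterns}

Let $H=(V,\cE)$ be a $k$-uniform simple hypergraph with $n$ vertices and maximum degree at most $\Delta$, where $k\ge2$ and $\Delta\ge1$. For $A\subseteq V$, let $\cE(A)$ be the set of hyperedges that meet $A$, and let $N(A)$ be their union. We fix
\[
Q:=q^{k-1}\qquad\text{and}\qquad\gamma:=\frac1{16k}.
\]

Each hyperedge $f$ comes with a set of \emph{forbidden patterns} in $[q]^f$, any two of which differ at every vertex of $f$. Hence there are at most $q$ of them, and the colour of one vertex of $f$ agrees with at most one. We assume that this pattern can be found in time $O(k)$. A partial colouring \emph{violates} $f$ if it colours all of $f$ by a forbidden pattern. A colouring is \emph{proper} if it violates no hyperedge, and $Z(H)$ is the number of proper colourings. Ordinary colourings forbid the $q$ constant patterns. A $k$-CNF formula has $q=2$ and one pattern per hyperedge.

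\subsection{Safe states and the local lemma}

A \emph{state} is a triple $I=(F,\sigma,b)$. Here $F\subseteq\cE$ is the set of \emph{active} hyperedges, $\sigma$ is a partial colouring called the \emph{pinning}, and $b\in(0,\gamma]^V$ is the vector of \emph{budgets}. A vertex is \emph{pinned} if $\sigma$ colours it, and \emph{free} otherwise. We write $I+f=(F\cup\{f\},\sigma,b)$.

Let $\Omega(I)=\Omega(F,\sigma)$ be the set of all $X\in[q]^V$ that extend $\sigma$ and violate no hyperedge of $F$. Let $Z(I)=Z(F,\sigma)$ be its size. The \emph{weight} $w_\sigma(f)$ is the probability that a uniformly random extension of $\sigma$ violates $f$.

\begin{definition}[safe state]
A state $(F,\sigma,b)$ is \emph{safe} if $\sigma$ violates no hyperedge of $F$, and every free vertex $u$ satisfies
\begin{equation}\label{eq:safe}
b_u+\sum_{f\in F:\,u\in f}w_\sigma(f)\le2\gamma.
\end{equation}
\end{definition}

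Switching off hyperedges preserves safety. The \emph{initial state} $I_0$ has all hyperedges active, all vertices free, and all budgets equal to $\gamma$. It is safe when $\Delta/Q\le\gamma$, which we assume until Section~\ref{sec:hard}.

We use the local lemma in the following standard form (compare \cite{HSS11,WW22}).

\begin{lemma}\label{lem:lll}
If $(F,\sigma,b)$ is safe, then $Z(F,\sigma)>0$, and every set $A$ of free vertices satisfies
\[
Z(F,\sigma)\ge(1-4\gamma)^{|A|}\,Z(F\setminus\cE(A),\sigma).
\]
For $|A|\le k$ the factor $(1-4\gamma)^{|A|}$ is at least $3/4$.
\end{lemma}

\begin{proof}
The last claim holds because $4\gamma k=1/4$. We prove the inequality by induction on $|F|$. By removing one vertex at a time, it suffices to treat $A=\{u\}$. We may assume that $F_0:=F\setminus\cE(\{u\})\ne F$.

Let $f\in F\setminus F_0$ and let $B$ be its set of free vertices. In $\Omega(F_0\setminus\cE(B),\sigma)$ the vertices of $B$ are unconstrained, so exactly a $w_\sigma(f)$ fraction of this set violates $f$. The set contains $\Omega(F_0,\sigma)$, and by induction its size is at most $\frac43Z(F_0,\sigma)$. Summing over $f$ and using \eqref{eq:safe} gives $Z(F,\sigma)\ge(1-\frac83\gamma)Z(F_0,\sigma)$, as required. Positivity follows by taking $A$ to be the set of all free vertices.
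\end{proof}

\subsection{Bernoulli factories}

The next result is the case $C=2$, $\epsilon=1/2$ of Huber's linear Bernoulli factory.

\begin{lemma}[{\cite[Theorem 1]{Hub16}}]\label{lem:huber}
Given independent tosses of a coin with unknown bias $\beta\le1/4$, one can produce a toss of bias $2\beta$ using at most $38$ tosses, and $O(1)$ other operations, in expectation.
\end{lemma}

\begin{corollary}\label{cor:factory}
Given independent tosses of a coin with unknown bias $\bar a\ge3/4$, one can produce a toss of bias $1/(2\bar a)$ within the same bounds.
\end{corollary}

\begin{proof}
Let $\beta=1-\bar a$ and repeat the following. With probability $1/2$ output heads. Otherwise toss a $2\beta$-coin, and output tails if it shows tails. The probability of outputting heads is $\frac12\sum_{i\ge0}\beta^i=1/(2\bar a)$. This is also the expected number of $2\beta$-coins tossed, and it is less than $1$.
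\end{proof}

\section{Algorithm}

\subsection{Trails}

For $T\subseteq V$, let $\overline T$ be the union of $T$ and all hyperedges that have at least two vertices in $T$. Set $\theta:=\lceil\log_2Q\rceil$.

\begin{definition}[trail]
A \emph{trail} is a sequence $P=(S_0,S_1,\dots,S_j)$ of the following form, where $T_i:=S_0\cup\dots\cup S_i$. The set $S_0$ consists of one vertex, the \emph{root}. For $i\ge1$, the \emph{step} $S_i$ is a hyperedge that meets $S_{i-1}$ and is not contained in $T_{i-1}$.

The step $S_i$ is \emph{special} if $|S_i\cap\overline{T_{i-1}}|\ge2$, and \emph{ordinary} otherwise. The trail is \emph{closed} if it has $\theta$ steps or three special steps, and \emph{open} otherwise. We require every proper prefix of a trail to be open.
\end{definition}

We write $T(P)=T_j$, and $Pf$ for the trail $P$ followed by the step $f$. The trail with root $v$ and no steps is denoted by $(v)$.

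\subsection{The sampling algorithm}

Algorithm~\ref{alg:main} pins the vertices in turn, using four mutually recursive subroutines. In each subroutine the input state is $I=(F,\sigma,b)$, and $S$ denotes the last member of the trail $P$. The symbol $\bot$ stands for rejection. States are passed by value, so a call whose result is discarded has no effect.

\begin{algorithm}[ht]
\caption{Sampling algorithm}\label{alg:main}
$I\gets I_0$\;
\For{$v\in V$}{
  \lIf{$v$ is free in $I$}{$I\gets\Pin(I,(v))$}
}
\Return the pinning of $I$\;
\end{algorithm}

The subroutine $\Pin$ colours the free vertices of $S$ by rejection sampling. Each proposal is tested by $\Try$.

\begin{algorithm}[ht]
\caption{$\Pin(I,P)$}
\Repeat{$J\ne\bot$}{
  draw $\tau\in[q]^S$ uniformly at random, and let $J\gets\Try(I,P,\tau)$\;
}
\Return $J$\;
\end{algorithm}

\begin{algorithm}[ht]
\caption{$\Try(I,P,\tau)$}
let $A$ be the set of free vertices of $S$\;
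$J\gets(F\setminus\cE(A),\ \sigma\cup\tau_A,\ b)$\tcp*{the start state of the call}
\lIf{$P$ is closed}{$J\gets\Seal(J,T(P))$}
\For{$f\in F\cap\cE(A)$}{
  $J\gets\Add(J,P,f)$\;
  \lIf{$J=\bot$}{\Return $\bot$}
}
\Return $J$\;
\end{algorithm}

The subroutine $\Add$ restores one hyperedge $f$, or rejects with the probability that $f$ is violated. The hyperedge $f$ always contains a pinned vertex, so at most one of its forbidden patterns agrees with $\sigma$. The subroutine $\Seal$ pins all of $N(T)$.

\begin{algorithm}[ht]
\caption{$\Add(I,P,f)$}\label{alg:add}
let $B$ be the set of free vertices of $f$, and let $w\gets w_\sigma(f)$\;
\lIf{$w=0$}{\Return $I+f$}
\lIf{$B=\emptyset$}{\Return $\bot$}
let $\pi$ be the forbidden pattern of $f$ that agrees with $\sigma$\tcp*{now $w=q^{-|B|}$}
mark each $u\in B$ independently with probability $\min\{1,w/b_u\}$\;
\If{some vertex is marked}{
  $J\gets\Pin(I,Pf)$\;
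  \Return $\bot$ if the pinning of $J$ violates $f$, and $J+f$ otherwise\;
}
\If{a coin of bias $2w$ shows heads}{
  let the first coin show heads if and only if $\Try(I,Pf,\pi)\ne\bot$\;
  obtain a second coin from Corollary~\ref{cor:factory}, where each input toss draws a fresh uniform $\tau\in[q]^f$ and shows heads if and only if $\Try(I,Pf,\tau)\ne\bot$\;
  \lIf{both coins show heads}{\Return $\bot$}
}
\Return $(F\cup\{f\},\ \sigma,\ b-w\one_B)$\;
\end{algorithm}

\begin{algorithm}[ht]
\caption{$\Seal(I,T)$}
\Repeat{the pinning of $J$ violates no hyperedge of $F\cap\cE(T)$}{
  $J\gets(F\setminus\cE(T),\sigma,b)$\;
  \For{$v\in N(T)$}{
    \lIf{$v$ is free in $J$}{$J\gets\Pin(J,(v))$}
  }
}
\Return $J$ with its active set replaced by $F$\;
\end{algorithm}

In every call to $\Try$ the set $A$ is non-empty, and $T(P)$ is pinned in the start state. If $P$ is closed, then after sealing every $f\in\cE(A)$ is fully pinned, so $\Add$ makes no recursive call. Thus whenever $\Add$ does recurse, $P$ is open, $f$ meets $S$, and $f\not\subseteq T(P)$. So $Pf$ is indeed a trail.

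The \emph{history} of a call to $\Try$ is the sequence of the sets $S$ of all calls to $\Try$ on the recursion stack, from the outermost one to the call itself. For a history $h$, let $W(h)$ be the union of its members.

\begin{observation}\label{obs:history}
The history $h$ of a call is a concatenation $P_1\cdots P_r$ of trails, the last of which is the trail of the call. For $i<r$, the trail $P_i$ is closed and the root of $P_{i+1}$ lies in $N(T(P_i))$. The sets $T(P_i)$ are pairwise disjoint. In the start state of the call, $W(h)$ is pinned and every hyperedge disjoint from $W(h)$ is active.
\end{observation}

\begin{proof}
Pinnings only grow along the stack, and a hyperedge is switched off only if it meets a member of $h$. A nested trail begins only inside $\Seal(\cdot,T(P_i))$, at a free vertex of $N(T(P_i))$. The hyperedges of $\cE(T(P_i))$ are inactive in all calls nested there, so none of them can become a step of a later trail.
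\end{proof}

\section{Proof of the main theorem}

Theorem~\ref{thm:main} follows from the next statement, with $C=\max\{500,Q_0\}$.

\begin{theorem}\label{thm:general}
There is an absolute constant $Q_0$ such that the following holds for every simple $k$-uniform hypergraph with forbidden patterns. If $Q\ge\max\{500k^3\Delta,Q_0\}$, then Algorithm~\ref{alg:main} returns a sample from $\mu$ in expected time $O(k^3\Delta n\log q)$. If its loop is run only over $R\subseteq V$, it returns a sample from the marginal of $\mu$ on $R$ in expected time $O(k^3\Delta|R|\log q)$, not counting the initialisation of $I_0$.
\end{theorem}

The proof rests on three lemmas. The first is proved in Section~\ref{sec:correct}.

\begin{lemma}\label{lem:exact}
Algorithm~\ref{alg:main}, run over any $R\subseteq V$, halts almost surely, and the colours that it gives to $R$ follow the marginal of $\mu$ on $R$.
\end{lemma}

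The other two bound the size of the recursion, and are proved in Section~\ref{sec:recursion}. For a trail $P=(S_0,\dots,S_j)$, define
\[
\omega(P):=\prod_{i=1}^j55k^2\,q^{-|S_i\setminus T_{i-1}|}.
\]

\begin{lemma}\label{lem:calls}
The expected number of calls to $\Try$ with history $P_1\cdots P_r$ is at most $\prod_{i=1}^r2\omega(P_i)$.
\end{lemma}

\begin{lemma}\label{lem:trails}
There is an absolute constant $Q_0$ such that, if $Q\ge\max\{500k^3\Delta,Q_0\}$, then for every $v\in V$,
\[
\sum_P\omega(P)\le\frac43\qquad\text{and}\qquad\sum_{P\text{ closed}}\omega(P)\,|N(T(P))|\le\frac14,
\]
where both sums are over trails with root $v$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The output has the right law by Lemma~\ref{lem:exact}. Fix the root of $P_1$, and sum the bound of Lemma~\ref{lem:calls} over $P_r,P_{r-1},\dots,P_1$ in this order. By Observation~\ref{obs:history} and Lemma~\ref{lem:trails}, the last trail contributes a factor of at most $8/3$. Each earlier trail, together with the choice of the next root, contributes at most $1/2$. The expected number of calls to $\Try$ is therefore at most
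\[
|R|\sum_{r\ge1}\frac83\cdot2^{1-r}<6|R|.
\]

We store a single state and keep a log of changes. Discarding a result then costs no more than computing it did. Since $|T(P)|\le k\theta$, scanning all hyperedges of $\cE(T(P))$ takes time $O(k^2\theta\Delta)$. This also bounds the time to decide whether the last step is special, the expected non-recursive work of one $\Try$ and its calls to $\Add$, and the non-recursive work of one round of $\Seal$. A round of $\Seal$ either calls $\Try$ or, if $N(T)$ is already pinned, is the only round. So the expected time is $O(k^2\theta\Delta|R|)$, and $\theta=O(k\log q)$.
\end{proof}

\begin{remark}
The constant $Q_0$ is large, but it can be avoided for small parameters. Lemmas~\ref{lem:exact} and~\ref{lem:calls} hold for any $\theta\ge1$. With $\theta=1$, the two sums in Lemma~\ref{lem:trails} are at most $1+55k^2\Delta/Q$ and $55k^4\Delta^2/Q$. The conclusion of Theorem~\ref{thm:general} then holds whenever $Q\ge220k^4\Delta^2$. This covers all parameters allowed in \cite{FGW22}, where $Q\ge100^{k-1}\Delta^2$.
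\end{remark}

\begin{corollary}\label{cor:count}
Under the hypothesis of Theorem~\ref{thm:general}, for $0<\epsilon<1$ one can estimate $Z(H)$ within relative error $\epsilon$, with probability at least $3/4$, in expected time $O(k^3\Delta^2(n/\epsilon)^2\log q)$.
\end{corollary}

\begin{proof}
Order the hyperedges as $f_1,\dots,f_m$, where $m\le n\Delta/k$. Then $Z(H)=q^n\prod_ip_i$, where $p_i$ is the probability that a uniform proper colouring of $(V,\{f_1,\dots,f_{i-1}\})$ does not violate $f_i$. As in the proof of Lemma~\ref{lem:lll}, $1-p_i\le4/(3Q)$. Estimate each $p_i$ from $t=\lceil n/\epsilon^2\rceil$ independent samples on $R=f_i$, undoing the changes after each sample. The product of the estimates is unbiased, and its relative variance is at most $\exp(2m/(tQ))-1\le\epsilon^2/4$. Chebyshev's inequality completes the proof.
\end{proof}

\section{Analysis of the subroutines}\label{sec:correct}

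In this section we prove Lemma~\ref{lem:exact}, in a stronger form that will also control the running time.

\subsection{Refinements}

For $X\in[q]^V$, $U\subseteq V$ and a safe state $I=(F,\sigma,b)$, define
\[
\psi_{X,U}(I):=\frac{\one[X\text{ extends }\sigma]}{Z(I)}\prod_{u\in U}\frac{\gamma\,\one[u\text{ is free}]}{b_u},
\]
and let $\psi_{X,U}(\bot):=0$. The colouring $X$ is not required to be proper.

\begin{definition}[refinement]
Let $I=(F,\sigma,b)$ be safe and let $F'\supseteq F$. A random $J$ is an \emph{$F'$-refinement} of $I$ if it has the following two properties.
\begin{itemize}
\item $J$ is either $\bot$ or a safe state with active set $F'$ whose pinning extends $\sigma$.
\item For all $X$ and $U$ we have $\Ex\,\psi_{X,U}(J)\le\psi_{X,U}(I)$, with equality if $U=\emptyset$ and $X\in\Omega(F',\sigma)$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:rules}
Let $I=(F,\sigma,b)$ be safe.
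\begin{enumerate}
\item[(a)] If $J$ is an $F'$-refinement of $I$, then $\Pr[J\ne\bot]=Z(F',\sigma)/Z(I)$.
\item[(b)] Let $J$ be an $F'$-refinement of $I$. Given $J\ne\bot$, let $J'$ be an $F''$-refinement of $J$, and otherwise let $J'=\bot$. Then $J'$ is an $F''$-refinement of $I$.
\item[(c)] Let $I^-=(F^-,\sigma,b)$ with $F^-\subseteq F$. Draw independent $F$-refinements of $I^-$ until one differs from $\bot$. This takes $Z(I^-)/Z(I)$ rounds in expectation, and the result is an $F$-refinement of $I$.
\item[(d)] Suppose that all hyperedges of $F'\setminus F$ are fully pinned. Return $\bot$ if $\sigma$ violates one of them, and $(F',\sigma,b)$ otherwise. This is an $F'$-refinement of $I$.
\item[(e)] Suppose that $A$ is a set of free vertices that meets no active hyperedge. For uniform $\tau\in[q]^A$, the state $(F,\sigma\cup\tau,b)$ is an $F$-refinement of $I$.
\end{enumerate}
\end{lemma}

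\begin{proof}
(a) If $J\ne\bot$, the members of $\Omega(F',\sigma)$ that extend the pinning of $J$ form the set $\Omega(J)$. Hence $\sum_{X\in\Omega(F',\sigma)}\psi_{X,\emptyset}(J)=\one[J\ne\bot]$. Now take expectations.

(b) The inequality follows by conditioning on $J$. For the equality, let $X\in\Omega(F'',\sigma)$. Then $\Ex[\psi_{X,\emptyset}(J')\mid J]=\psi_{X,\emptyset}(J)$: this holds by definition if $X$ extends the pinning of $J$, and otherwise both sides vanish. Also $X\in\Omega(F',\sigma)$, so $\Ex\,\psi_{X,\emptyset}(J)=\psi_{X,\emptyset}(I)$.

(c) By (a) and Lemma~\ref{lem:lll}, a round succeeds with probability $Z(I)/Z(I^-)>0$. Conditioning on success multiplies $\Ex\,\psi_{X,U}$ by $Z(I^-)/Z(I)$. The same factor turns $\psi_{X,U}(I^-)$ into $\psi_{X,U}(I)$.

(d) If $\sigma$ violates a new hyperedge, then $\Omega(F',\sigma)=\emptyset$. Otherwise neither $Z$ nor the sums in \eqref{eq:safe} change.

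(e) The weights of active hyperedges do not change, $Z$ is divided by $q^{|A|}$, and $X$ agrees with $\tau$ with probability $q^{-|A|}$. So we have equality unless $U$ meets $A$, and in that case the expectation is zero.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:exact}}

\begin{lemma}\label{lem:spec}
On a safe input $I=(F,\sigma,b)$, each subroutine halts almost surely and passes only safe states to other subroutines. Moreover:
\begin{itemize}
\item $\Try$ returns an $F$-refinement of its start state;
\item $\Pin$ returns an $F$-refinement of $I$ in which $S$ is pinned, after at most $4/3$ calls to $\Try$ in expectation;
\item $\Seal$ returns an $F$-refinement of $I$ in which $N(T)$ is pinned;
\item $\Add$ returns an $(F\cup\{f\})$-refinement of $I$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on the number of free vertices of $I$, and treat the subroutines in the order listed. This is legitimate because $\Try$ pins at least one vertex before it calls anything.

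The start state of $\Try$ is safe, since no active hyperedge meets $A$. The claim for $\Try$ follows by induction and Lemma~\ref{lem:rules}(b).

By parts (e) and (b), one round of $\Pin$ is an $F$-refinement of $(F\setminus\cE(A),\sigma,b)$. The claim for $\Pin$ follows from part (c) and Lemma~\ref{lem:lll}.

By parts (b) and (d), one round of $\Seal$ together with its final test is an $F$-refinement of $(F\setminus\cE(T),\sigma,b)$. The claim for $\Seal$ follows from part (c).

It remains to treat $\Add$. If $w=0$, then $I+f$ is safe and $Z(I+f)=Z(I)$. If $w>0$ and $B=\emptyset$, then part (d) applies. So suppose that $B\neq\emptyset$ and $w=q^{-|B|}$. By part (a), the call $\Try(I,Pf,\tau)$ succeeds with probability
\[
a(\tau)=\frac{Z(F,\sigma\cup\tau_B)}{w\,Z(F\setminus\cE(B),\sigma)}.
\]
The average of $a(\tau)$ over $\tau$ is $\bar a=Z(I)/Z(F\setminus\cE(B),\sigma)$. This is at least $3/4$ by Lemma~\ref{lem:lll}, so Corollary~\ref{cor:factory} applies. If no vertex is marked, then $\Add$ rejects with probability
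\[
2w\cdot a(\pi)\cdot\frac1{2\bar a}=\frac{Z(F,\sigma\cup\pi_B)}{Z(I)}=1-\frac{Z(F\cup\{f\},\sigma)}{Z(I)},
\]
and otherwise it returns $I'=(F\cup\{f\},\sigma,b-w\one_B)$.

Let $\rho=\prod_{u\in B}\max\{0,1-w/b_u\}$ be the probability that no vertex is marked. If $\rho>0$, then the budgets in $I'$ are positive. The left side of \eqref{eq:safe} is the same in $I'$ as in $I$, so $I'$ is safe. The unmarked branch therefore contributes
\begin{equation}\label{eq:unmarked}
\rho\,\frac{Z(I')}{Z(I)}\,\psi_{X,U}(I')=\rho\,\psi_{X,U}(I)\prod_{u\in U\cap B}\Bigl(1-\frac w{b_u}\Bigr)^{-1}
\end{equation}
to the expectation of $\psi_{X,U}$. If $\rho=0$, it contributes nothing. The marked branch has probability $1-\rho$. By parts (b) and (d), it returns an $(F\cup\{f\})$-refinement of $I$ in which $B$ is pinned.

If $U\cap B\ne\emptyset$, then the marked branch contributes $0$, and \eqref{eq:unmarked} is at most $\psi_{X,U}(I)$ by the definition of $\rho$. If $U\cap B=\emptyset$, then the unmarked branch contributes $\rho\,\psi_{X,U}(I)$, and the marked branch contributes at most $(1-\rho)\psi_{X,U}(I)$. The last bound is an equality when $U=\emptyset$ and $X\in\Omega(F\cup\{f\},\sigma)$.
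\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exact}]
The final state $J$ is an $\cE$-refinement of $I_0$ in which $R$ is pinned. Given $J$, draw a uniform element of $\Omega(J)$. It equals a given proper colouring $X$ with probability $\Ex\,\psi_{X,\emptyset}(J)=1/Z(H)$, so it has law $\mu$. On $R$ it agrees with the output.
\end{proof}

\section{Analysis of the recursion}\label{sec:recursion}

\subsection{Proof of Lemma~\ref{lem:calls}}

For $W\subseteq V$ and $x\in[q]^{V\setminus W}$, let $\Psi^W_{x,U}$ be the sum of $\psi_{X,U}$ over all $X$ that extend $x$. A refinement does not increase $\Psi^W_{x,U}$ in expectation. We will only evaluate it on states in which $W$ is pinned, and for these
\begin{equation}\label{eq:Psi}
\Psi^W_{x,U}(I)=\frac{\one[x\text{ agrees with }\sigma\text{ outside }W]}{Z(I)}\prod_{u\in U}\frac{\gamma\,\one[u\text{ is free}]}{b_u}.
\end{equation}
For a history $h$ with last member $S$, and for $\tau\in[q]^S$, define
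\[
M(h,\tau):=\max_{x,U}\ \Ex\sum_J\Psi^{W(h)}_{x,U}(J)\qquad\text{and}\qquad M(h):=\sum_{\tau\in[q]^S}M(h,\tau).
\]
Here $J$ runs over the start states of all calls to $\Try$ with history $h$ and third argument $\tau$, counted with multiplicity. For the empty history let $M(\emptyset):=1/Z(H)$, which bounds every $\psi_{X,U}(I_0)$.

We bound the growth of $M$ when the history is extended by a hyperedge, and then when it is extended by a root.

\begin{lemma}\label{lem:edge}
If $hf$ is a history whose last member is a hyperedge $f$, then $M(hf)\le41k^2M(h)$.
\end{lemma}

\begin{proof}
Write $W=W(h)$, and let $S$ be the last member of $h$. Every call with history $hf$ is a child of a call with history $h$. Fix such a parent call, with third argument $\tau$ and start state $J$. It invokes $\Add(I,P,f)$ at most once, on a state $I$ obtained from $J$ by refinements. Setting $I=\bot$ if there is no such invocation, we have
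\begin{equation}\label{eq:parent}
\Ex\bigl[\Psi^W_{y,U}(I)\bigm|J\bigr]\le\Psi^W_{y,U}(J)\qquad\text{for all }y\text{ and }U.
\end{equation}

Suppose that this invocation makes recursive calls. By simplicity, $f\cap S$ is a single vertex. It belongs to the set $A$ of the parent, so its colour is given by $\tau$. Hence the pattern $\pi$ in Algorithm~\ref{alg:add} is determined by $h$, $f$ and $\tau$, and does not depend on $I$. If no forbidden pattern of $f$ agrees with $\tau$ at this vertex, then the parent has no children with history $hf$.

Fix $\tau'\in[q]^f$, and condition on $I=(F,\sigma,b)$ with $B\ne\emptyset$ and $w=q^{-|B|}$. Some vertex is marked with probability at most $\sum_{u\in B}w/b_u$, and then $\Pin$ makes at most $4/3$ calls in expectation. The factory makes at most $38$ calls in expectation. Each of these calls draws its third argument uniformly, after the decision to make the call. So the expected number of children with third argument $\tau'$ is at most
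\begin{equation}\label{eq:children}
\frac43q^{-k}\sum_{u\in B}\frac w{b_u}+2w\bigl(\one[\tau'=\pi]+38q^{-k}\bigr).
\end{equation}
All of them have the start state $J'=(F\setminus\cE(B),\sigma\cup\tau'_B,b)$, and
\begin{equation}\label{eq:Zchild}
Z(J')=q^{-|B|}Z(F\setminus\cE(B),\sigma)\ge w\,Z(I).
\end{equation}

Fix $U\subseteq V$ and $x\in[q]^{V\setminus(W\cup f)}$. Let $y\in[q]^{V\setminus W}$ extend $x$ by $\pi$ on $f\setminus W$. We claim that
\begin{equation}\label{eq:key}
w\,\Psi^{W\cup f}_{x,U}(J')\le\Psi^W_{y,U}(I)\qquad\text{and}\qquad\frac w{b_u}\Psi^{W\cup f}_{x,U}(J')\le\frac1\gamma\Psi^W_{y,U\cup\{u\}}(I)\quad\text{for }u\in B.
\end{equation}
If $U$ meets $B$, then both left sides vanish. Otherwise we compare the factors in \eqref{eq:Psi}. Since $\sigma$ agrees with $\pi$, the colouring $y$ agrees with $\sigma$ outside $W$ exactly when $x$ agrees with $\sigma$ outside $W\cup f$. The products over $U$ are the same for $I$ and $J'$, and adding $u$ to $U$ multiplies the one for $I$ by $\gamma/b_u$. The claim now follows from \eqref{eq:Zchild}.

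By \eqref{eq:children} and \eqref{eq:key}, given $I$, the expected sum of $\Psi^{W\cup f}_{x,U}$ over the children with third argument $\tau'$ is at most
\[
\frac{4q^{-k}}{3\gamma}\sum_{u\in f}\Psi^W_{y,U\cup\{u\}}(I)+\bigl(2\cdot\one[\tau'=\pi]+76q^{-k}\bigr)\Psi^W_{y,U}(I).
\]
This bound also holds when there are no children. Its coefficients and indices do not depend on $I$. We may therefore apply \eqref{eq:parent} and sum over all parents, grouped by $\tau$. Writing $\pi=\pi(\tau)$, we get
\[
M(hf,\tau')\le\sum_\tau\Bigl(\frac{4k}{3\gamma}q^{-k}+2\cdot\one[\tau'=\pi(\tau)]+76q^{-k}\Bigr)M(h,\tau).
\]
Summing over $\tau'$ gives $M(hf)\le(\frac{64}3k^2+78)M(h)\le41k^2M(h)$.
\end{proof}

\begin{lemma}\label{lem:root}
If $hv$ is a history whose last member is a root $\{v\}$, then $M(hv)\le\frac43q\,M(h)$.
\end{lemma}

\begin{proof}
Write $W=W(h)$. The calls with history $hv$ are made by invocations $\Pin(I,(v))$. We first show that, for all $y$ and $U$,
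\begin{equation}\label{eq:pins}
\Ex\sum_I\Psi^W_{y,U}(I)\le M(h),
\end{equation}
where the sum is over these invocations. If $h$ is empty, there is at most one, and its input is obtained from $I_0$ by refinements. So \eqref{eq:pins} holds in this case.

Otherwise each invocation lies inside $\Seal(J,T)$, where $J$ is the start state of a call with history $h$. Let $J^-$ be $J$ with $\cE(T)$ switched off. Each round of $\Seal$ contains at most one of the invocations, on a state obtained from $J^-$ by refinements. A round therefore contributes at most $\Psi^W_{y,U}(J^-)$ in expectation. Whether a round takes place depends only on earlier rounds, and the expected number of rounds is $Z(J^-)/Z(J)$ by Lemma~\ref{lem:rules}(c). The expected total, given $J$, is thus at most
\[
\frac{Z(J^-)}{Z(J)}\,\Psi^W_{y,U}(J^-)=\Psi^W_{y,U}(J).
\]
Summing over the calls with history $h$ proves \eqref{eq:pins}.

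Now fix a colour $c$. An invocation $\Pin(I,(v))$ makes at most $4/(3q)$ calls with third argument $c$ in expectation. Their start state $J'$ satisfies $Z(J')\ge Z(I)/q$. As $v$ is free in $I$, we have $\Psi^{W\cup\{v\}}_{x,U}(J')\le q\,\Psi^W_{y,U}(I)$ for any fixed extension $y$ of $x$ to $v$. With \eqref{eq:pins} this gives $M(hv,c)\le\frac43M(h)$. Summing over $c$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:calls}]
Let $h=P_1\cdots P_r$ have $m$ steps in total, and let $W=W(h)$. By Lemmas~\ref{lem:edge} and~\ref{lem:root},
\[
M(h)\le\frac{(\frac43q)^r(41k^2)^m}{Z(H)}.
\]
Let $\mathcal X$ be the set of colourings of $V\setminus W$ that violate no hyperedge disjoint from $W$. Lemma~\ref{lem:lll}, applied to $I_0$, gives
\[
|\mathcal X|=q^{-|W|}Z(\cE\setminus\cE(W),\emptyset)\le\bigl(q(1-4\gamma)\bigr)^{-|W|}Z(H).
\]

Let $J$ be the start state of a call with history $h$. By Observation~\ref{obs:history}, restriction to $V\setminus W$ maps $\Omega(J)$ injectively into $\mathcal X$. Hence $\sum_{x\in\mathcal X}\Psi^W_{x,\emptyset}(J)\ge1$. The expected number of these calls is therefore at most
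\[
|\mathcal X|\,M(h)\le\bigl(\tfrac43q\bigr)^r(41k^2)^m\bigl(q(1-4\gamma)\bigr)^{-|W|}.
\]
The trails are disjoint, so each root accounts for one vertex of $W$, and each step $S_i$ accounts for $|S_i\setminus T_{i-1}|\le k$ vertices. Since $(1-4\gamma)^{-k}\le4/3$, a root contributes a factor of at most $16/9<2$, and a step contributes at most $55k^2q^{-|S_i\setminus T_{i-1}|}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:trails}}

\begin{proof}
Let $P=(S_0,\dots,S_j)$ be an open trail with $s-1$ special steps, where $s\in\{1,2,3\}$, and let $T=T(P)$. We bound the sum of $\omega(Pf)/\omega(P)$ over the possible next steps $f$.

There are at most $k\Delta$ ordinary steps, and each has $k-1$ vertices outside $T$. Together they contribute at most $55k^3\Delta/Q\le1/8$.

A special step contains a vertex of $S_j$ and a second vertex of $\overline T$. By simplicity these two vertices determine it. Simplicity also gives $|\overline T|\le k|T|^2$, and $|T|\le k\theta$. So there are at most $k^4\theta^2$ special steps.

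We claim that any next step $f$ satisfies $|f\cap T|\le s+1$. As $f$ is not a member of $P$, each $S_i$ adds at most one vertex to $f\cap T$. Once $|f\cap T_{i-1}|\ge2$, we have $f\subseteq\overline{T_{i-1}}$. If $S_i$ then adds a further vertex of $f$, it contains both that vertex and a vertex of $S_{i-1}$, so $S_i$ is special. Hence $|f\cap T|\le2+(s-1)$, as claimed. Since $f\not\subseteq T$, it follows that
\[
|f\setminus T|\ge\max\{1,k-1-s\}\ge\frac{k-1}{s+1}.
\]
The special steps therefore contribute at most
\[
\eta_s:=55k^6\theta^2\,Q^{-1/(s+1)}.
\]

We have $\theta=\lceil\log_2Q\rceil$ and $k\le\theta+1$, so $55k^6\theta^2$ is bounded by a fixed polynomial in $\log Q$. For large $Q_0$ we thus have $\eta_s\le1/8$. The trails with root $v$ and $j$ steps then have total weight at most $4^{-j}$, which proves the first inequality.

The trails with $\theta$ steps have total weight at most $4^{-\theta}\le Q^{-2}$. Every other closed trail consists of three special steps, each preceded by a possibly empty run of ordinary steps. These trails have total weight at most $(8/7)^3\eta_1\eta_2\eta_3\le2\eta_1\eta_2\eta_3$. Finally, $|N(T(P))|\le k^2\theta\Delta\le\theta Q$ for every trail $P$. Since $\frac12+\frac13+\frac14=\frac{13}{12}$, the second sum in the lemma is at most
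\[
\theta Q\Bigl(Q^{-2}+2(55k^6\theta^2)^3\,Q^{-13/12}\Bigr).
\]
This is at most $1/4$ when $Q_0$ is a sufficiently large absolute constant.
\end{proof}

\section{Hardness of sampling}\label{sec:hard}

In this section we prove Theorem~\ref{thm:hard}. As in \cite{GGW21}, we go through the antiferromagnetic Potts model. Given a simple graph $G'$, enlarge each edge to a hyperedge by adding $k-2$ private vertices. The resulting hypergraph $H$ is simple and has the same maximum degree as $G'$. Summing over the colours of the private vertices gives
\begin{equation}\label{eq:potts}
Z(H)=q^{(k-2)|E(G')|}\,Z',\qquad\text{where}\quad Z':=\sum_{\chi:V(G')\to[q]}\bigl(1-q^{2-k}\bigr)^{\mathrm{mono}(\chi)}
\end{equation}
and $\mathrm{mono}(\chi)$ is the number of monochromatic edges. For even $q$, the Potts model with edge weight below $1-q/\Delta$ is hard to approximate \cite{SS14,GSV15}, so \eqref{eq:potts} already gives hardness for $\Delta>q^{k-1}$. To treat all $q\ge3$ we use the gap version of $3$-colouring.

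\begin{lemma}[\cite{Pet94}; see also \cite{BOT02}]\label{lem:gap}
There are constants $d$ and $\delta>0$ for which the following is $\mathbf{NP}$-hard. Given a graph $G_0$ with $N$ vertices and maximum degree at most $d$, distinguish the case that $G_0$ is $3$-colourable from the case that every assignment of three colours leaves at least $\delta dN$ edges monochromatic.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Choose an absolute constant $\xi\in(0,1)$, and then an absolute integer constant $L$, such that
\[
3\Bigl(5\xi+\xi\ln\frac1\xi\Bigr)\le\frac\delta4,\qquad L\xi^2\ge5,\qquad\frac{3\ln(\mathrm{e}(1+L))}{L}\le\frac\delta4.
\]
Let $G$ be the Cartesian product of $G_0$ and $K_3$. Form $G'$ by replacing each vertex of $G$ with a cloud of $s:=Lq^{k-1}$ vertices, and each edge with a complete bipartite graph. The maximum degree of $G'$ is at most $C'q^{k-1}$, where $C':=(d+2)L$. Put
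\[
a:=\lfloor q/3\rfloor,\qquad\lambda:=\ln(1+1/a),\qquad\Phi:=3\ln a+\lambda(q-3a).
\]
Note that $1/q\le\lambda\le1/a\le5/q$.

Suppose first that $G_0$ is $3$-colourable. Then $G$ splits into three independent sets of size $N$. Split $[q]$ into three palettes, each of size $a$ or $a+1$, and use one palette on the clouds of each independent set. The product of the palette sizes is $\mathrm{e}^\Phi$, so $Z'\ge\exp(sN\Phi)$.

Now suppose that the second case of Lemma~\ref{lem:gap} holds. An independent set of $G$ is a proper $3$-colouring of a subset of $V(G_0)$, so it has size at most $(1-\delta)N$. Group the colourings $\chi$ by the empirical distribution $p_v$ of colours in each cloud $v$, and let $\mathrm{Ent}$ denote entropy in nats. Since $1-q^{2-k}\le\exp(-Lq/s)$, one group contributes at most $\exp(s\Xi)$ to $Z'$, where
\[
\Xi:=\sum_{v\in V(G)}\mathrm{Ent}(p_v)-Lq\sum_{uv\in E(G)}\langle p_u,p_v\rangle.
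\]

Let $A_v:=\{c:p_v(c)\ge\xi/q\}$. The colours outside $A_v$ have total mass at most $\xi$. Gibbs' inequality, with weight $1$ on $A_v$ and weight $\xi$ elsewhere, gives
\[
\mathrm{Ent}(p_v)\le\ln(|A_v|+\xi q)+\xi\ln\frac1\xi.
\]
Every integer $x\ge0$ satisfies $\ln(x+\xi q)\le\ln a+\lambda(x-a)+5\xi$. For $x\ge a$ this follows from $\ln x\le\ln a+\lambda(x-a)$ and $q/a\le5$. For $x<a$ it follows from the tangent to $\ln$ at $a$, since $\lambda\le1/a$. We also have
\[
Lq\langle p_u,p_v\rangle\ge\frac{L\xi^2}{q}|A_u\cap A_v|\ge\lambda|A_u\cap A_v|.
\]
Combining these bounds,
\[
\Xi\le3N(\ln a-\lambda a)+\frac{\delta N}4+\lambda\Bigl(\sum_v|A_v|-\sum_{uv\in E(G)}|A_u\cap A_v|\Bigr).
\]
The last bracket is a sum over colours $c$ of the number of vertices minus the number of edges in the subgraph induced by $\{v:c\in A_v\}$. Each such term is at most the independence number of $G$. So the bracket is at most $q(1-\delta)N$. Using $\lambda q\ge1$, we obtain $\Xi\le N(\Phi-3\delta/4)$.

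Since $s\ge Lq$, the number of groups is at most $\binom{s+q}{q}^{3N}\le\exp(\delta sN/4)$. Hence $Z'\le\exp(sN(\Phi-\delta/2))$. By \eqref{eq:potts}, an FPRAS for $Z(H)$ would distinguish the two cases of Lemma~\ref{lem:gap}.

Finally, an approximate sampler would give such an FPRAS, by the telescoping product used for Corollary~\ref{cor:count}. Every factor in that product is at least $1-1/q$, because each hyperedge has a private vertex.
\end{proof}

\end{document}
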